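\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\m}{\mathfrak m}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
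\newcommand{\ratl}{\dashrightarrow}

\begin{document}

\title[Modular toroidal compactifications are cofinal]{Modular toroidal compactifications of the moduli space of K3 surfaces are cofinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every degree, every toroidal compactification of the moduli space of polarized K3 surfaces is dominated by a toroidal compactification which is the normalization of a moduli space of KSBA stable pairs. In particular, the Gross--Hacking--Keel--Siebert compactification becomes modular after a subdivision of its fan. The polarizing divisor is glued from valuatively independent bases, which we obtain from cusp models over higher dimensional bases.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We show that any toroidal compactification of the moduli space of polarized K3 surfaces acquires a modular interpretation once its fan is suitably subdivided. This applies in particular to the compactification proposed by Gross, Hacking, Keel, and Siebert \cite{GHKS} and studied by Hulek, Lehn, and Liese \cite{HLL}.

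By the Torelli theorem, the moduli space of K3 surfaces of degree $2d$ with ADE singularities is an arithmetic quotient
\[
\sF_{2d}=\Gamma_{2d}\backslash\sD_{2d}.
\]
It has two kinds of compactifications. An admissible fan $\Sigma$ defines a toroidal compactification $\sF_{2d}^\Sigma$ \cite{AMRT}, and a semifan defines a semitoric one \cite{Loo03}. Their local structure is explicit, but their boundary points have no evident geometric meaning. On the other hand, a choice of divisor $R$ in a multiple of the polarization of the generic surface $X$ defines a compactification $\ol\sF{}_{2d}^R$ by stable pairs $(X,\eps R)$. We call a toroidal or semitoric compactification \emph{modular} if it is the normalization of some $\ol\sF{}_{2d}^R$.

Alexeev and Engel \cite{AE23} found a modular semitoric compactification in each degree. They start from a divisor, the sum of the rational curves in the polarizing system, and obtain a semifan by an existence argument. The GHKS program goes in the opposite direction: it starts from a fan and asks for modularity. Our main result solves this problem for every fan, up to subdivision.

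\begin{theorem}[See Section~\ref{section proof}]\label{theorem main}
Let $d\geq1$ and let $\Sigma$ be an admissible fan or semifan for $\sF_{2d}$. There is a choice of polarizing divisor $R$, defined on every surface in $\sF_{2d}$, such that the normalization of $\ol\sF{}^R_{2d}$ is a toroidal compactification whose fan refines $\Sigma$.
\end{theorem}

Applying this to the semifan of \cite{HLL}, we obtain

\begin{corollary}
In each degree in which the GHKS compactification is defined, there is a modular toroidal compactification with a morphism
$(\ol\sF{}^R_{2d})^\nu\to\sF_{2d}^{\mathrm{GHKS}}$ extending the identity of $\sF_{2d}$.
\end{corollary}

Since every fan has a proper refinement, we also obtain

\begin{corollary}
For every $d$ there are infinitely many modular toroidal compactifications of $\sF_{2d}$. They form a directed system whose inverse limit is the inverse limit of all toroidal compactifications.
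\end{corollary}

We do not claim that $\sF_{2d}^\Sigma$ itself is modular. The divisor $R$ depends on $\Sigma$ and on other choices, and we give no bound for its degree.

\subsection{Strategy of the proof and outline of the paper}
To extend $(X,\eps R)$ over a toroidal compactification, we need $R$ to avoid the triple points of all degenerate surfaces. These points move in complete families of dimension $18$, so a general ample divisor meets them. We call a divisor \emph{good} if it avoids them on suitable models. A sum of good sections is good provided that their valuations have different slopes everywhere on the dual complexes of the degenerate surfaces. The proof has three steps.
\begin{itemize}
\item Near each torus fixed point of a toroidal compactification, we construct good sections $a,b$ with everywhere different slopes.
\item Given a fine fan, we glue monomials in these sections with the help of modular forms $t_\sigma$ which peak on its maximal cones $\sigma$. This gives global good sections
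\[
s^\pm\approx\sum_\sigma t_\sigma^N\,a_\sigma^{K\pm j_\sigma}\,b_\sigma^{K\mp j_\sigma}.
\]
\item The tropical curves of $s^+$ and $s^-$ cross each other over the walls of the fan. A convexity argument shows that the stable pair compactification detects these walls.
\end{itemize}

Section~\ref{section moduli} recalls the compactifications, and Section~\ref{section models} constructs models of the universal family. In Section~\ref{section good} we prove that these models are equisingular along the boundary and deduce that goodness does not depend on the model. The three steps are carried out in Sections~\ref{section bases}, \ref{section divisor}, and~\ref{section fan}.

\subsection{Previous work}
The prototype is Alexeev's theorem that the second Voronoi compactification of $\mathcal A_g$ is modular \cite{Ale02}. Explicit modular compactifications were found for K3 surfaces of degree two in \cite{AET23} and for elliptic K3 surfaces in \cite{ABE22}. The closest result to ours is \cite{AE23}, from which we use the characterization of semitoric compactifications. We do not use its theory of recognizable divisors, and we do not use mirror symmetry.

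Our cusp models are multiparameter versions of those in \cite{GHKS,HLL}, and the skeleton is the essential skeleton of \cite{KS06,NX16}. We take the notion of valuative independence from Li \cite{Li25}. Blum and Liu \cite{BL26} constructed valuatively independent bases for degenerations over a discretely valued field. The idea of deducing their existence from the flatness of a multigraded Rees module is theirs, and Proposition~\ref{proposition rees} adapts it to a toroidal base. The polyhedral subdivision in Proposition~\ref{proposition semitoric} follows \cite{AK00}. The new points are the goodness of these bases along entire boundary strata, the gluing, and the control of the resulting fan.

\subsection*{Notation and terminology}
We work over $\C$ and follow \cite{KM98,Kol13} for singularities of pairs. Polyhedral sets are rational and conical. A \emph{PL function} on a finite cone complex is continuous, and linear on the cones of a finite rational subdivision. The letter $C$ denotes a positive constant which may change from line to line.

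\section{Moduli spaces of K3 surfaces and their compactifications}\label{section moduli}

This section fixes notation and states the results on compactifications that we use.

\subsection{The universal family}
Let $\Gamma\subset\Gamma_{2d}$ be a neat normal subgroup of finite index, and put $G=\Gamma_{2d}/\Gamma$ and $U=\Gamma\backslash\sD_{2d}$. The variety $U$ is smooth of dimension $19$. It carries a $G$-equivariant projective family $X\to U$ of polarized K3 surfaces with ADE singularities, see \cite[\S2]{AE23}. The geometric generic fiber is smooth of Picard rank one. We write $\omega$ for the Hodge bundle, which is ample on the Baily--Borel compactification $U^\BB$, and for its pullbacks. A $G$-invariant, relatively ample, effective divisor $R\subset X$ which is flat over $U$ defines a divisor on every surface in $\sF_{2d}$.

\subsection{Toroidal compactifications}
We refer to \cite{AMRT}. A zero dimensional cusp of $U^\BB$ has a lattice $N$ of signature $(1,18)$, with dual $M$, and an arithmetic group acting freely on the open positive cone in $N_{\mathbb R}$. Modular forms have Fourier expansions $g=\sum_{\beta\in M}c_\beta z^\beta$. A vector $\lambda$ in the rational closure of the positive cone defines the valuation
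\[
v_\lambda(g)=\min\{\beta(\lambda)\mid c_\beta\neq0\}.
\]
A fan $\Sigma$ defines a compactification $B_\Sigma$ of $U$. The valuations $v_\lambda$, for all cusps together, form the finite cone complex $\sC$ of $B_\Sigma$. Up to subdivision it is independent of $\Sigma$. Its isotropic rays are said to be of \emph{type II}, and $\sC^\circ$ denotes their complement. For a cone $\sigma$ we put $\sigma^\circ=\sigma\cap\sC^\circ$.

For a rational $\lambda\neq0$, let $S_\lambda=U\sqcup\del S_\lambda$ be the smooth variety obtained by adding to $U$ the open stratum of the ray of $\lambda$. If $\lambda\in\sC^\circ$, then $\del S_\lambda$ is a torus. The union $U^\II$ of the $S_\lambda$ of type II is the part of $B_\Sigma$ not lying over a zero dimensional cusp. It is independent of $\Sigma$.

We call a fan \emph{fine} if it is simplicial and projective, each cone has at most one isotropic ray, and the rays of each cone lie in distinct orbits. Projectivity means that there is a positive PL function $\psi$ on $\sC$ which is strictly concave with respect to $\Sigma$ at each cusp. Then $A_\psi=\sO(-\sum_\rho\psi(\rho)D_\rho)$ is ample over $U^\BB$, where $\rho$ runs over the primitive generators of the rays and $D_\rho$ is the corresponding divisor. Any finitely many fans or semifans have a common regular fine refinement, which can be chosen $G$-invariant.

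We fix a PL function $|\lambda|\geq0$ on $\sC$ that vanishes exactly on the type II rays. We use the following two facts repeatedly, on $\sC$ and on finite cone complexes over $\sC$. Both are checked on the rays of a subdivision.
\begin{itemize}
\item A PL function which is nonnegative over the type II rays is at least $-C|\lambda|$.
\item A nonnegative PL function which is positive on a closed polyhedral subset of $\sC^\circ$ is at least $\eps|\lambda|$ there, for some $\eps>0$.
\end{itemize}

\subsection{Stable pairs}
For $0<\eps\ll1$, the space $\ol\sF{}^R_{2d}$ is the closure of the locus of pairs $(X_u,\eps R_u)$ in the coarse moduli space of stable pairs. It is projective and independent of $\eps$, see \cite{KX20,AET23,AE23}.

\begin{theorem}[{\cite[\S5]{AE23}}]\label{theorem sandwich}
A normal compactification of $\sF_{2d}$ which is dominated by a toroidal compactification and dominates the Baily--Borel compactification is semitoric.
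\end{theorem}

We also use \emph{Koll\'ar's criterion} \cite[4.54, 4.55]{Kol23}. Let $f\colon(Y,\Delta)\to S$ be a projective morphism from a normal pair to a smooth variety, and let $D_1,\dots,D_r$ be the divisors of a system of coordinates at $c\in S$. Then $f$ is locally stable near $c$ if and only if $(Y,\Delta+\sum f^*D_i)$ is lc near $f^{-1}(c)$. Locally stable morphisms are flat with slc fibers.

\section{Birational geometry of degenerations}\label{section models}

In this section we construct $K$-trivial models of $X$ over various bases. The arguments are standard applications of the minimal model program (MMP).

A \emph{base} is a smooth quasi-projective variety $S$ with an snc divisor $\del S$ and a morphism $S\setminus\del S\to U$. We require this morphism to be dominant, unless $S$ is a curve, in which case we require it to map to the locus of smooth surfaces. Let $X_S\to S\setminus\del S$ be the pullback of $X$. The local monodromies are unipotent, and $\omega$ is the canonical extension of the Hodge bundle to $S$.

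For a divisorial valuation $E$ of $\C(X_S)$ with a center on $S$, put
\[
A(E)=1+\ord_E(\Omega\wedge\theta),
\]
where $\Omega$ and $\theta$ are generators of $\omega$ and $\sO(K_S+\del S)$ at this center. In the canonical bundle formula for $X_S$, the moduli part on every snc birational model of $S$ is the pullback of $\omega$, see \cite{Kol07}. Equivalently,
\begin{equation}\label{eq cbf}
A(E)\geq A_{(S,\del S)}\bigl(E|_{\C(S)}\bigr),
\end{equation}
with equality for some $E$ above each divisorial valuation of $S$. Here $A_{(S,\del S)}$ is the log discrepancy.

\begin{definition}
A \emph{model} over $S$ is a projective morphism $f\colon Y\to S$ extending $X_S$, with $Y$ normal, such that $A(E)=0$ for every component $E$ of $\del Y:=f^{-1}(\del S)_{\mathrm{red}}$. It is a \emph{dlt model} if $Y$ is $\Q$-factorial and $(Y,\del Y)$ is dlt. It is a \emph{cusp model} if $Y$ is $\Q$-factorial and the preimage of each component of $\del S$ is irreducible.
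\end{definition}

On a model we have $K_Y+\del Y\sim f^*(K_S+\del S+\omega)$, and $A$ is the log discrepancy of $(Y,\del Y)$. By \eqref{eq cbf},
\begin{equation}\label{eq lc}
(Y,\del Y+f^*H)\text{ is lc whenever }\del S+H\text{ is snc.}
\end{equation}
In particular, $\Q$-factorial models are klt. The lc centers of a dlt model are its \emph{strata}, that is, the components of intersections of components of $\del Y$.

Let $Z\to S$ be a projective extension of a resolution of $X_S$, with $Z$ smooth and with the same generic fiber as $X_S$. Assume that the exceptional divisors and the preimage of $\del S$ form an snc divisor $\Theta$. Let $\Theta_0\subset\Theta$ be the sum of the components with $A=0$. The \emph{skeleton} $\Sk(S)$ is the cone complex of monomial valuations of $(Z,\Theta_0)$. Its rational points are the divisorial valuations with $A=0$, so it is independent of $Z$ up to subdivision.

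\begin{lemma}\label{lemma existence}
Let $S$ be a dominant base.
\begin{enumerate}
\item There is a birational contraction from $Z$ to a dlt model $Y$ which is an isomorphism at the generic points of the strata of $\Theta_0$. If $Z$ dominates a model $Y'$, we may assume that $Y$ dominates $Y'$.
\item Given a divisorial point of $\Sk(S)$ above each component of $\del S$, there is a cusp model with these boundary divisors.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $K_Z+\Theta\sim_S\sum_{E\subset\Theta}A(E)E$. By \eqref{eq cbf} this divisor is effective and very exceptional: it is vertical and omits a component above each prime divisor of $S$. By \cite[Theorem~1.8]{Bir12}, an MMP with scaling over $S$, or over $Y'$, terminates and contracts it. The MMP is an isomorphism away from its support. For (2), let $Z$ contain the chosen divisors, and lower the coefficient of each of them in $\Theta$ by $\eps$ times its multiplicity in the pullback of $\del S$. The new log canonical divisor is $\Q$-linearly equivalent over $S$ to an effective divisor whose support is the rest of $\Theta$, so the same theorem applies.

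In both cases the result is isomorphic to $X_S$ in codimension one over $S\setminus\del S$. The fibers of $X_S$ are integral and the generic one has Picard rank one. So $X_S$ is $\Q$-factorial of relative Picard rank one, and the result equals $X_S$ over $S\setminus\del S$.
\end{proof}

We may replace $Z$ by toroidal blow-ups. Thus there are dlt models whose cone complex refines a given subdivision of $\Sk(S)$, and on which the closures of finitely many given divisors of $X_S$ contain no stratum.

\begin{lemma}\label{lemma flat}
Let $Y$ be a model such that each component of $\del Y$ dominates a component of $\del S$.
\begin{enumerate}
\item Locally on $S$, the normalized pullback of $Y$ to a suitable Kummer cover ramified along $\del S$ is a locally stable model.
\item Let $Y$ be a cusp model and $D$ a Weil divisor which is ample on the generic fiber. Then $\sO(D)$ is Cohen--Macaulay and flat over $S$, and $f_*\sO(D)$ is locally free and commutes with base change.
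\end{enumerate}
\end{lemma}
\begin{proof}
Extract roots of an order divisible by all multiplicities of $f^*\del S$. The result is a model with $\del Y=f^*\del S$, so (1) follows from \eqref{eq lc} and Koll\'ar's criterion. In particular $f$ is equidimensional. In (2), the sheaf $\sO(D)$ is Cohen--Macaulay by \cite[Corollary~5.25]{KM98}, hence flat. A cusp model has relative Picard rank one, so $D$ is $f$-ample, and $K_Y$ is numerically $f$-trivial. The higher direct images of $\sO(D)$ vanish by Kawamata--Viehweg.
\end{proof}

\section{Equisingularity and good divisors}\label{section good}

We now compare the fibers of a model over special boundary points with the general ones. Until Definition~\ref{definition good}, let $S$ be a dominant base such that $\del S$ is smooth and connected of dimension $k$, with nontrivial monodromy around it. Let $t$ be a local equation of $\del S$.

For $c\in\del S$, choose $H=H_1+\dots+H_k$ through $c$ such that $\del S+H$ is snc and the general surface over the curve $T=\bigcap H_i$ is smooth. Let $\Sk_T$ be the set of $y\in\Sk(T)$ with $y(t)=1$, where $T$ is shrunk around $c$. A \emph{fiber center} of a model $Y$ is the center on $Y_T\subset Y$ of a point of some $\Sk_T$.

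\begin{proposition}\label{proposition equisingular}
Let $Y$ be a dlt model over $S$, let $V$ be a stratum, and let $c\in\del S$.
\begin{enumerate}
\item The map $V\to\del S$ is flat with reduced fibers. The pair $(Y,\del Y+f^*H)$ is snc at the generic points of $V_c$.
\item The fiber centers over $c$, for any choice of $T$, are the irreducible components of the $V_c$, where $V$ runs over all strata.
\item The irreducible components of $V_c$ are disjoint.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \eqref{eq lc}, adjunction, and Koll\'ar's criterion, $V\to\del S$ is locally stable. A generic point $\eta$ of $V_c$ is an lc center of $(Y,\del Y+f^*H)$. Its codimension equals the number of $\Q$-Cartier boundary divisors through it. By \cite[Proposition~34]{dFKX}, the pair is \'etale locally at $\eta$ the quotient of an snc pair by a diagonal abelian group, which we may take without reflections. The divisors $f^*H_i$ are Cartier, so the group acts trivially on their equations and fixes the preimage of $V$ pointwise. Since $Y$ is smooth at the generic point of $V$, the group is trivial.

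(2) The threefold $Y_T$ is Cohen--Macaulay and, by (1), regular in codimension one. By adjunction it is a model over $T$. For a minimal stratum $W$, each generic point $\eta$ of $W_c$ gives a closed simplex $\Delta_\eta\subset\Sk_T$ of monomial valuations. These simplices have disjoint interiors. We claim that they cover $\Sk_T$. For general $c$ and $T$ this holds because $Y_T$ is dlt by Bertini.

After a sufficiently ramified base change, $X_T$ has a Kulikov model, and the skeleton is its dual complex. Let $\lambda$ be the monodromy invariant. By \cite{FS86}, see also \cite[\S3]{AE23}, the dual complex is a sphere with $\lambda^2$ triangles if $\lambda^2>0$. If $\lambda^2=0$, it is an interval whose length is the divisibility of $\lambda$. The monodromy is the same for all $c$ and $T$. Thus the lattice volume of the skeleton, after a base change of fixed order, is independent of $c$ and $T$.

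The volume of the preimage of $\Delta_\eta$ depends only on the multiplicities in $f^*\del S$ of the components through $W$. The Stein factorization of $W\to\del S$ is \'etale by (1), so $W_c$ has at least as many components as the general fiber. Hence the preimages of the $\Delta_\eta$ have full volume in the sphere or interval, and the claim follows. Together with (1) it gives (2).

(3) The intersection of two components of $V_c$ is a union of lc centers of $Y_T$. If it is nonempty, it contains one of the points $\eta$ above. But $V_c$ is smooth at $\eta$ by (1).
\end{proof}

The proof shows that the minimal strata have relative dimension $0$ in type III and $1$ in type II. In type III they are finite \'etale over $\del S$ and lie entirely in the snc locus of $(Y,\del Y)$. Parts (1) and (3), together with the constancy of intersection numbers in flat families, also give:
\begin{itemize}
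\item[$(*)$] If a morphism from $Y$ to a projective $S$-scheme lowers the dimension of a component of $V_c$, then it lowers the dimension of $V$, and conversely.
\end{itemize}

\begin{proposition}\label{proposition comparison}
Let $Y$ and $Y'$ be models over $S$. There are dlt models $Y_1\to Y$ and $Y_2\to Y'$ such that $Y_1\ratl Y_2$ and its inverse are isomorphisms at the generic points of all fiber centers.
\end{proposition}
\begin{proof}
Let $Z$ dominate $Y$ and $Y'$, and let $Y_1\to Y$ be given by Lemma~\ref{lemma existence}. Then $Y_1\ratl Y'$ is a birational contraction which is regular at the generic points of the strata. Let $D$ be the transform of a general very ample divisor of $Y'$. It is big and movable, and contains no stratum. Run a $(K+\del Y_1+\eps D)$-MMP with scaling over $S$. Subtracting a small multiple of $f^*\del S$ makes the pair klt, so by \cite{BCHM} the MMP ends with a dlt model $Y_2\to Y'$. Each step is a flop of dlt models whose exceptional loci, on both sides, contain no stratum. It suffices to show that they contain no fiber center.

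By $(*)$, no fiber center of positive dimension is contracted on either side. Suppose that an exceptional locus contains a fiber center $Q$, which we may take to be minimal. If $Q$ is a curve, the contracted curves through its points sweep out a component of the fiber. This component is contracted, a contradiction.

If $Q$ is a point, it lies on three boundary components $V_1,V_2,V_3$. A contracted curve through $Q$ is not a fiber center, so it lies in only one of them, say $V_1$. It meets $V_2$ and $V_3$ positively. On the other side of the flop, the contracted curves are therefore negative on $V_2$ and $V_3$, and lie in $V_2\cap V_3$. So they are fiber centers, again a contradiction.
\end{proof}

\begin{corollary}\label{corollary comparison}
\begin{enumerate}
\item Let $R$ be an effective divisor on $X_S$. Consider the models $Y$ on which the closure of $R$ is $\Q$-Cartier and contains no lc center of $(Y,\del Y)$. If it contains no fiber center on one of them, then it contains none on any of them.
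\item Let $Y'$ be a cusp model whose boundary divisor $E$ appears on a dlt model $Y$. Then $Y\ratl Y'$ is an isomorphism at the generic points of $E_c$, and their images are all the generic points of $Y'_c$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Proposition~\ref{proposition comparison} it suffices to study morphisms from dlt models. In (1), the closure of $R$ pulls back to the closure of $R$, and the condition says that it has order zero at all points of all $\Sk_T$. In (2), by $(*)$ a component of the fiber is contracted exactly when the boundary divisor containing it is. At the generic points of the other components, the morphism is an isomorphism by Zariski's main theorem.
\end{proof}

\begin{definition}\label{definition good}
An effective divisor on $X_S$ is \emph{good} if it contains no fiber center on the models of Corollary~\ref{corollary comparison}(1). A divisor on $X$ is \emph{good at $\lambda$} if it is good over $S_\lambda$. It is \emph{good} if it is flat over $U$ and good at all rational $\lambda\neq0$. We apply the same terms to sections of line bundles.
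\end{definition}

Working on a common model, we see that sums of good divisors are good. Goodness is also preserved by the cover $t=t'^m$. Indeed, fiber centers do not depend on $T$, so we may compute them upstairs with the preimage of $T$.

\subsection{The skeleton of the universal family}
For smooth toroidal compactifications $B$, the skeleton $\Sk:=\Sk(B)$ is independent of $B$. Restriction of valuations is a PL map $\pi\colon\Sk\to\sC$, with fibers $\Sk_\lambda$. For rational $\lambda\in\sC^\circ$, the fiber is the dual complex of a dlt model over $S_\lambda$. It is connected and of pure dimension two. We regard functions on $\sC$ as functions on $\Sk$.

\begin{lemma}\label{lemma open}
Over $\sC^\circ$, the map $\pi$ is open and $\Sk$ has pure dimension $21$.
\end{lemma}
\begin{proof}
For openness it suffices to lift a rational direction $\mu$ at $\lambda=\pi(x)$ to a rational point $x$. Choose $B$ with a two dimensional cone $\tau$ which has $\lambda$ as a ray and extends in the direction $\mu$. Choose a dlt model over $B$ on which $x$ is a divisor $V$. This divisor maps onto the boundary divisor of $\lambda$. Over the generic point of the stratum of $\tau$, it therefore meets a component $V'$ of the preimage of the other boundary divisor. The edge from $V$ to $V'$ lifts $\mu$. Purity follows, since the fibers over rational points have pure dimension two.
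\end{proof}

\begin{lemma}\label{lemma level}
After shrinking $\Gamma$, the following holds for all rational $\lambda\in\sC^\circ$.
\begin{enumerate}
\item Each minimal stratum $W$ of a dlt model over $S_\lambda$ maps isomorphically to $\del S_\lambda$.
\item Let $\varphi\in\C(X)^*$. If $x(\varphi)$ is constant on a nonempty open subset of $\Sk_\lambda$, then $x(\varphi/g-1)>0$ for some rational point $x$ of this subset and some $g\in\C(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in\Sk$ of rational rank $21$, consider the value group of $x$ modulo that of $\pi(x)$. Since $\Sk$ has finitely many cones, one integer $m$ kills the torsion of all these groups. Shrink $\Gamma$ so that each lattice $N$ is replaced by a sublattice of $mN$. By Abhyankar's lemma, the new value group of $x$ is generated by the old one and the new value group of $\pi(x)$. Thus all the quotients become torsion free.

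Along $W$ we have $t=y_1^{a_1}y_2^{a_2}y_3^{a_3}$ up to a unit. The normal directions of the three boundary components form a $\mathbb G_m^3$-torsor over $W$. It maps to the punctured normal bundle of $\del S_\lambda$, which is $\TT=\Spec\C[M]$. Dividing by the identity component of the kernel of the character $(a_1,a_2,a_3)$, we get a connected finite \'etale cover $\TT'\to\TT$ of degree $\gcd(a_i)\cdot\deg(W/\del S_\lambda)$.

Suppose that the degree is not one. The cover is an isogeny, so for some prime $r$ and some $\beta\notin rM$ the function $z^\beta$ is an $r$-th power on $\TT'$. Let $x$ be an interior point of the triangle of $W$, and let $g\in\C(U)$ have initial form $z^\beta$ at $\lambda$. Then $x(g/u^r-1)>0$ for some $u\in\C(X)$. The same inequality holds at nearby points $x'$ of rational rank $21$, which exist by Lemma~\ref{lemma open}. There $x'(u)=\beta(\pi(x'))/r$ gives a nonzero torsion element, a contradiction.

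So $\TT'=\TT$, which proves (1). For (2), choose the model so that $\varphi$ is a monomial times a unit at the generic point of each $W$. On a triangle where $x(\varphi)$ is constant, the initial form of $\varphi$ is a homogeneous rational function on $\TT'=\TT$.
\end{proof}

From now on $\Gamma$ is as in Lemma~\ref{lemma level}. We fix a regular fine fan $\Sigma_0$ with an integral function $\psi_0$, a dlt model $Y_0\to B_{\Sigma_0}$, and a very ample line bundle $L$ on $Y_0$. For a rational section $s$ of $L^n\otimes\omega^l$, we define the PL function
\[
h_s\colon\Sk\to\mathbb R,\qquad h_s(x)=x(s),
\]
using a local generator at the center of $x$ on $Y_0$. Two sections are \emph{transverse at $\lambda$} if $h_s-h_{s'}$ is not constant on any nonempty open subset of $\Sk_\lambda$.

\begin{lemma}\label{lemma sum}
Let $\lambda\in\sC^\circ$ be rational, and let $s=\sum s_i+r$, where all terms are regular on $X$ over a neighborhood of $\del S_\lambda$. Suppose that the $s_i$ are good and pairwise transverse at $\lambda$, and that $h_r>\min_ih_{s_i}$ on $\Sk_\lambda$. Then $s$ is good at $\lambda$, and $h_s=\min_ih_{s_i}$ on $\Sk_\lambda$.
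\end{lemma}
\begin{proof}
Choose a dlt model on which the closures of the $\ddiv s_i$ contain no stratum, and such that on each triangle one of the $h_{s_i}$ is minimal. Let $W$ be a minimal stratum, and let $h_{s_1}$ be minimal on its triangle. By goodness, at \emph{every} point of $W$ the ratio $s_i/s_1$ is a unit times a monomial in $y_1,y_2,y_3$. The exponents are nonnegative, and not all zero if $i\neq1$. The function $r/s_1$ is regular near $W$ and vanishes on it. Hence $s/s_1=1$ on $W$.
\end{proof}

\section{Cusp models and valuatively independent bases}\label{section bases}

The goal of this section is Proposition~\ref{proposition charts}, which provides good transverse sections locally on $\sC^\circ$.

Let $\sigma$ be a maximal cone of a fine fan $\Sigma^+$, and let $\xi\in B_{\Sigma^+}$ be the corresponding point. If $\sigma$ has a type II ray, we call its generator $e$. Otherwise, all conditions involving $e$ are to be omitted. An affine neighborhood $B$ of $\xi$ has an \'etale map to the toric variety $U_\sigma$, compatible with the boundaries. In this section $z^\beta$ denotes the pullback of a character under this map. We shrink $B$ so that its closed strata are irreducible and contain $\xi$.

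Fix $n\geq1$ and let $\sV=f_*L^n$, a vector bundle on $U^\II$. A basis $(\vartheta_p)$ of its generic fiber is \emph{orthogonal at} $x\in\Sk$ if
\[
h_{\sum g_p\vartheta_p}(x)=\min_p\bigl(v_{\pi(x)}(g_p)+h_{\vartheta_p}(x)\bigr)\qquad\text{for all }g_p\in\C(U).
\]

\begin{proposition}\label{proposition rees}
Let $x_1,\dots,x_k$ be nonzero rational points of $\Sk$ over $\sigma$. After shrinking $B$, the bundle $\sV$ has a basis over $B\cap U$ which is orthogonal at all $x_j$.
\end{proposition}
\begin{proof}
We may assume that the $x_j$ are integer valued and that each ray of $\sigma$ contains some $\lambda_j=\pi(x_j)$. Consider the toric morphism
\[
\TT\times\mathbb A^k\to U_\sigma,\qquad(u,\tau)\mapsto u\prod_j\lambda_j(\tau_j),
\]
and put $S=B\times_{U_\sigma}(\TT\times\mathbb A^k)$. This is a base with $S\setminus\del S=(B\cap U)\times\mathbb G_m^k$ and with irreducible boundary divisors $\{\tau_j=0\}$. Its coordinate ring is the Rees algebra
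\[
\mathcal R=\bigoplus_{m\in\Z^k}\{g\in\sO(B\cap U)\mid v_{\lambda_j}(g)\geq m_j\text{ for all }j\}\,\tau^{-m}.
\]
Extend $x_j$ to $\C(X)(\tau)$ by $\tilde x_j(\sum\varphi_m\tau^m)=\min_m(x_j(\varphi_m)+m_j)$. This valuation is divisorial and lies above $\{\tau_j=0\}$. It is monomial with respect to $\Theta_0$ and the $\tau_i$, so $A(\tilde x_j)=0$. Let $Y$ be a cusp model with boundary divisors $\tilde x_1,\dots,\tilde x_k$. The Rees module
\[
\mathcal E=\bigoplus_{m\in\Z^k}\{s\in\sV(B\cap U)\mid h_s(x_j)\geq m_j\text{ for all }j\}\,\tau^{-m}
\]
equals $H^0(Y,\sO(D))$ for a Weil divisor $D$ extending $L^n$. By Lemma~\ref{lemma flat} it is a finitely generated projective $\mathcal R$-module.

Let $\m=(\m_\xi,\tau_1,\dots,\tau_k)$. Every nonzero homogeneous element of $\mathcal R/\m=\C[M]$ is invertible. So $\mathcal E/\m\mathcal E$ has a homogeneous basis, which lifts to elements $\vartheta_p\tau^{-m_p}$. The locus where these fail to be a basis is defined by a homogeneous ideal not contained in $\m$. This ideal contains an element of $\mathcal R_0=\sO(B)$ not vanishing at $\xi$. After inverting it, the $\vartheta_p\tau^{-m_p}$ are a basis of $\mathcal E$, and the $\vartheta_p$ are a basis over $B\cap U$.

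Suppose that $s=\sum g_p\vartheta_p$, with $g_p\in\sO(B\cap U)$, satisfies $h_s(x_j)\geq m_j$. Then $s\tau^{-m}\in\mathcal E$ if the other coordinates of $m$ are very negative. Hence $v_{\lambda_j}(g_p)+m_{p,j}\geq m_j$ for all $p$. As $h_{\vartheta_p}(x_j)\geq m_{p,j}$, this is orthogonality.
\end{proof}

Let $P\subset\Spec\widehat\sO_\xi$ be the preimage of $U^\II$. We call sections of $\sV_P$ \emph{formal}. If $\lambda$ is interior to $\sigma$, then $v_\lambda(\m_\xi)>0$. So $h_s$ is defined on $\Sk_\lambda$ for formal $s$, and $s$ has algebraic approximations $s'$ with $h_{s-s'}>h_s$ on $\Sk_\lambda$. We call $s$ good at $\lambda$ if such an $s'$ is. By Lemma~\ref{lemma sum} this does not depend on $s'$.

\begin{proposition}\label{proposition theta}
The bundle $\sV_P$ has a basis $(\vartheta_p)$ whose elements are good and pairwise transverse at every rational interior point $\lambda$ of $\sigma$.
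\end{proposition}
\begin{proof}
\emph{Orthogonality.} Apply Proposition~\ref{proposition rees} to finite sets which contain a fixed point over each ray of $\sigma$, and all boundary divisors of $Y_0$ over $e$. Multiplying the basis elements by monomials, we obtain bases of $\sV$ over $B\cap U^\II$. Using monomials with $\beta(e)=0$, we can also keep their values at the fixed points bounded, since $\sigma$ is simplicial. Express these bases in terms of one of them by matrices $g$. By orthogonality at the fixed points, there is a single $\beta$ with $\beta(e)=0$ such that all $z^\beta g$ and $z^\beta g^{-1}$ are regular at $\xi$.

Regard the Taylor coefficients of $z^\beta g$ and $z^\beta g^{-1}$ as countably many unknowns, subject to the equations $gg^{-1}=1$. Let $x$ be a rational point over the interior of $\sigma$. Orthogonality at $x$ says that $\sum_ph_{\vartheta_p}(x)-v_{\pi(x)}(\det g)$ takes its maximal possible value. The poles of $g^{\pm1}$ are bounded and $v_{\pi(x)}(\m_\xi)>0$, so this is a constructible condition on finitely many unknowns. We have a countable system of constructible conditions, and every finite subsystem has a solution. Since $\C$ is uncountable and algebraically closed, the whole system has a solution. It is a basis of $\sV_P$ which is orthogonal at all such $x$.

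\emph{Transversality.} Fix $\lambda$, and replace the basis by a close algebraic approximation. It is a basis over $U$ near $\del S_\lambda$, orthogonal at all rational points of $\Sk_\lambda$. Lemma~\ref{lemma level}(2), applied to $\vartheta_p/\vartheta_q$, shows that its elements are pairwise transverse.

\emph{Goodness.} Choose a dlt model over $S_\lambda$ on which the closure $R_p$ of $\ddiv\vartheta_p$ contains no stratum. Suppose that $R_p$ contains a point $w$ of a minimal stratum $W$, and let $c$ be the image of $w$. Let $Y$ be the blow-up of $W$, with exceptional divisor $E$. By Lemma~\ref{lemma level}(1), the fiber $E_c$ is the single plane over $w$. Let $Y'$ be the cusp model with boundary $E$. By Corollary~\ref{corollary comparison}(2), the fiber $Y'_c$ is irreducible, and $Y\ratl Y'$ is an isomorphism at its generic point.

Let $D$ be the divisor on $Y'$ whose sections are the sections $s$ of $L^n$ with $h_s(E)>h_{\vartheta_p}(E)$. By orthogonality at $E$, the bundle $f_*\sO(D)$ has a basis $(t^{m_q}\vartheta_q)_q$ near $c$, with $m_p=1$. By Lemma~\ref{lemma flat}, it restricts to a basis of the sections of $\sO(D)|_{Y'_T}$ over $T$. Therefore $\vartheta_p|_{X_T}$ is not a section of this sheaf.

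On the other hand, the local equation of $R_p$ vanishes at $w$, so its pullback to $Y_T$ vanishes along $E_c$. This means that $\vartheta_p|_{X_T}$ is a section of $\sO(D)|_{Y'_T}$ at the generic point of $Y'_c$. The sheaf is Cohen--Macaulay, so it is a section everywhere. This is a contradiction.
\end{proof}

\begin{proposition}\label{proposition charts}
There are integers $n\geq20$, $k$, $l$ and finitely many triples $(O,a,b)$, called \emph{charts}, with the following properties. The $O$ are open polyhedral sets covering $\sC^\circ$, and $a,b\in H^0(X,L^n\otimes\omega^l)$. Moreover:
\begin{enumerate}
\item $h_a$ and $h_b$ are at least $k\psi_0-C|\lambda|$ on $\Sk$, and at most $k\psi_0+C|\lambda|$ over $O$;
\item $a$ and $b$ are good and transverse at every rational $\lambda\in O$;
\item $h_a-h_b$ has a zero on $\Sk_\lambda$ for every rational $\lambda\in O$.
\end{enumerate}
\end{proposition}
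\begin{proof}
\emph{Step 1: a cover by cones.} Move the non-isotropic rays of $\Sigma_0$ slightly, equivariantly and rationally. The result is a fine fan $\Sigma^+$, with a function $\psi^+$ that equals $\psi_0$ on the type II rays. The non-isotropic rays of a cone move independently. So for a general perturbation, finitely many given points of $\sC^\circ$ lie on no wall. By induction on the dimension of the set not yet covered, the open maximal cones of finitely many such fans cover $\sC^\circ$.

For each of these cones $\sigma$, the PL function $d_\sigma(\lambda)=v_\lambda(\m_\xi)$ is positive exactly on the interior of $\sigma$. The open sets $O_\sigma=\{2d_\sigma>\max_{\sigma'}d_{\sigma'}\}$ cover $\sC^\circ$, and $d_\sigma\geq\eps|\lambda|$ on $O_\sigma$.

\emph{Step 2: formal sections.} Fix $\sigma$. Consider the irreducible components of the pullbacks to $P$ of the strata of $Y_0$ over $e$. Their number is independent of $n$. Each has positive relative dimension, so at least $n+1$ of the $\vartheta_p$ are nonzero on it. For $n\gg0$ we can therefore choose $\C$-linear combinations $a$ and $b$ of \emph{disjoint} sets of the $\vartheta_p$, neither of which vanishes identically on any of these components. By Proposition~\ref{proposition theta} and Lemma~\ref{lemma sum}, they are good and transverse at the rational interior points of $\sigma$.

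By Lemma~\ref{lemma open}, the part of $\Sk$ over the interior of $\sigma$ is covered by finitely many $21$ dimensional cones over $\sigma$. These correspond to closed points of a dlt model. On each of them $h_a$ is the valuation of a power series divided by a monomial, so it is PL. A point of the face over $e$ has one of the above components as its center, so $h_a$ vanishes on this face. Hence $|h_a|\leq C|\lambda|$, and likewise $|h_b|\leq C|\lambda|$.

\emph{Step 3: normalization.} Let $y_-(\lambda)<y_+(\lambda)$ be the minimum and maximum of $h_a-h_b$ on $\Sk_\lambda$. By Lemma~\ref{lemma open} they are continuous. They extend to PL functions on the closure of $O_\sigma$ which vanish at $e$. Finitely many of the open sets
\[
O=\{\lambda\in O_\sigma\mid y_-(\lambda)<\beta(\lambda)<y_+(\lambda)\},\qquad\beta\in M_\Q,\quad\beta(e)=0,
\]
cover $O_\sigma$. Indeed, subdivide its closure into cones on which $y_\pm$ are linear. On a cone containing $e$ take $\beta=(y_-+y_+)/2$, and on the others use compactness. For such an $O$, replace $(a,b)$ by $(a^m,z^{m\beta}b^m)$ and $n$ by $mn$, where $m$ is a common denominator of all $\beta$. As $\Sk_\lambda$ is connected, (3) holds.

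\emph{Step 4: approximation.} Choose a coherent extension $\sV'$ of $\sV$ to $B_{\Sigma^+}$ whose completion at $\xi$ contains $a$ and $b$. Let $\ell$ be the linear form of $\psi^+$ on $\sigma$. Fix $j$, and let $l\gg k\gg0$ be divisible. By Serre vanishing, $\sV'\otimes A_{\psi^+}^k\otimes\omega^l$ has global sections congruent to $z^{k\ell}a$ and $z^{k\ell}b$ modulo $\m_\xi^j$. Over $O_\sigma$ the errors have valuation at least $k\ell+(j\eps-C)|\lambda|$. For large $j$ they affect neither the functions $h$ nor goodness, so (2) and (3) persist. Over the type II rays, the new sections satisfy $h\geq k\psi^+=k\psi_0$. Together with $|\psi^+-\psi_0|\leq C|\lambda|$ and Step 2, this gives (1). The same $n,k,l$ can be used for all charts.
\end{proof}

\section{Construction of the divisor}\label{section divisor}

In this section we glue the charts. Let $\Sigma$ be a regular fine refinement of $\Sigma_0$. The morphism $B_\Sigma\to B_{\Sigma_0}$ has a relatively ample exceptional divisor. So we can choose an integral function $\psi$ for $\Sigma$ which is a multiple of $\psi_0$ on the type II rays. We call maximal cones $\sigma,\sigma'$ \emph{adjacent} if $\sigma^\circ\cap\sigma'^\circ\neq\emptyset$.

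Modular forms which do not vanish at the zero dimensional cusps have valuation zero and are good on $\sC^\circ$. We use them without further comment to equalize the powers of $\omega$.

\begin{lemma}\label{lemma peak}
For each maximal cone $\sigma$ of $\Sigma$ there is a modular form $t_\sigma$ such that the PL function $\delta_\sigma(\lambda)=v_\lambda(t_\sigma)-\psi(\lambda)$ is nonnegative, its zero set in $\sC^\circ$ is $\sigma^\circ$, and the initial form of $t_\sigma$ at each point of $\sigma^\circ$ is a monomial.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the pushforward of $A_\psi$ to $U^\BB$. The linear form $\ell$ of $\psi$ on $\sigma$ satisfies $\ell\geq\psi$, with equality exactly on $\sigma$. In particular it lies in the open dual cone. The sum of the translates of $z^\ell$ under the group of the cusp is thus an element of the completed stalk of $\mathcal I$ at the cusp of $\sigma$.

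For $l\gg0$, choose $t_\sigma\in H^0(\mathcal I\otimes\omega^l)$ congruent to this series modulo the maximal ideal of the cusp, and congruent to zero at the other zero dimensional cusps. The error has valuation at least $\psi+\eps|\lambda|$. The fan is fine, so a point of $\sigma^\circ$ lies in no other translate of $\sigma$. The claims follow.
\end{proof}

\begin{proposition}\label{proposition gluing}
Assign to each maximal cone $\sigma$ a chart $(O(\sigma),a_\sigma,b_\sigma)$ with $\sigma^\circ\subset O(\sigma)$. Then there are integers $K,N>0$ and $j_\sigma$, and good sections $s^+,s^-$ of $L^{2Kn}$ times a power of $\omega$, such that for rational $\lambda\in\sC^\circ$ we have on $\Sk_\lambda$
\begin{equation}\label{eq glued}
h_{s^\pm}=N\psi+\min_{\sigma\in I(\lambda)}\bigl(N\delta_\sigma+(K\pm j_\sigma)h_{a_\sigma}+(K\mp j_\sigma)h_{b_\sigma}\bigr).
\end{equation}
Here $I(\lambda)$ is a set of maximal cones. It includes those which contain $\lambda$, and each of its members is adjacent to all of those.
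\end{proposition}
\begin{proof}
Put $I(\lambda)=\{\sigma\mid\delta_\sigma(\lambda)<\eps|\lambda|\}$. Consider the following conditions on $\lambda$: it lies in $O(\sigma)$; the initial form of $t_\sigma$ at $\lambda$ is a monomial; every maximal cone containing $\lambda$ is adjacent to $\sigma$. Each of them fails on a closed polyhedral subset of $\sC^\circ$ disjoint from $\sigma^\circ$. For small $\eps$, all three therefore hold whenever $\sigma\in I(\lambda)$. The second one means that the closure of $\ddiv t_\sigma$ misses $\del S_\lambda$, so that $t_\sigma$ is good at $\lambda$.

Put $g_\sigma^\pm=a_\sigma^{K\pm j_\sigma}b_\sigma^{K\mp j_\sigma}$. We choose $0\leq j_\sigma\leq K$ such that, for either sign and $\sigma\neq\sigma'$, the sections $g^\pm_\sigma$ and $g^\pm_{\sigma'}$ are transverse on $O(\sigma)\cap O(\sigma')$. To do so, subdivide $\Sk$ into finitely many cones on which all $h_{a_\sigma}$ and $h_{b_\sigma}$ are linear. Consider a cone which meets some $\Sk_\lambda$, with $\lambda\in O(\sigma)\cap O(\sigma')$ rational, in dimension two. The slope of $h_{a_\sigma}-h_{b_\sigma}$ along its fibers is nonzero and independent of $\lambda$. Given $K$, $j_{\sigma'}$, and the sign, this cone thus excludes at most one value of $j_\sigma$. The number of excluded values is bounded independently of $K$. For large $K$ we can choose the $j_\sigma$ one after another.

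Now consider $\sum_\sigma t_\sigma^Ng_\sigma^\pm$, and put $\Psi=N\psi+2Kk\psi_0$. By Proposition~\ref{proposition charts}(1), a term with $\lambda\in\sigma$ has valuation at most $\Psi+C|\lambda|$ on $\Sk_\lambda$. A term with $\sigma\notin I(\lambda)$ has valuation at least $\Psi+(N\eps-C)|\lambda|$. Here $C$ does not depend on $N$, and we take $N\eps>2C$. Let $r$ be any section with $h_r>\Psi+C|\lambda|$ over $\sC^\circ$. By Lemma~\ref{lemma sum}, the section
\[
s^\pm=\sum_\sigma t_\sigma^Ng_\sigma^\pm+r
\]
satisfies \eqref{eq glued} and is good at all rational $\lambda\in\sC^\circ$.

We use $r$ to deal with the fibers over $U^\II$. On the type II rays $\Psi=k'\psi_0$ for some large $k'$. Over $U^\II$, the sum is therefore a regular section of $L^{2Kn}\otimes A_{\psi_0}^{k'}\otimes\omega^{l'}$ on $Y_0$. Let $r$ be a general section of this bundle among those lying in a fixed high power of the ideal of the zero dimensional cusps. Then $r$ satisfies the required inequality. For $l'\gg0$, these sections restrict to a space of dimension at least $2Kn+1>19$ on every integral curve in a fiber over $U^\II$. Since $\dim U^\II=19$, a dimension count shows that $s^\pm$ vanishes identically on no fiber over $U$, and on no component of a fiber of a minimal type II stratum. By Proposition~\ref{proposition equisingular}, it is good.
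\end{proof}

\section{The fan of the stable pair compactification}\label{section fan}

We first show that good divisors give semitoric compactifications. We then give a criterion for walls and deduce the main theorem.

\begin{proposition}\label{proposition semitoric}
Let $R\subset X$ be a good, $G$-invariant, relatively ample divisor. Then the normalization of $\ol\sF{}^R_{2d}$ is the semitoric compactification of a semifan $\Sigma_R$.
\end{proposition}
\begin{proof}
Choose a dlt model, over a smooth toroidal compactification, on which the closure of $R$ contains no stratum. Let $\kappa$ run over its cones. Choose a $G$-invariant regular fine fan $\Sigma'$, with function $\psi'$, such that each $\pi(\kappa)$ is a union of cones. The cones $\kappa\cap\pi^{-1}(\tau)$, for $\tau\in\Sigma'$, subdivide $\Sk$. We call them \emph{pieces}. Each piece maps onto a cone of $\Sigma'$, so their rays map onto rays.

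Take a dlt model over $B'=B_{\Sigma'}$ on which the closure of $R$ contains no stratum. Let $(Y,\del Y+\eps R_Y)$ be the lc model over $B'$ of the pair formed by its boundary and $\eps R$. It exists by \cite{BCHM}, as in the proof of Proposition~\ref{proposition comparison}. Then $Y$ is a model, and $R_Y$ is relatively ample and contains no lc center of $(Y,\del Y)$.

We claim that each component $x$ of $\del Y$ spans a ray of a piece. Otherwise $x=x'+x''$ inside a piece, where $x'$ is not proportional to $x$. Some member $D$ of a very ample system of the form $|\sO(mR_Y)\otimes A_{\psi'}^k\otimes\omega^l|$ contains the center of $x'$ but not the divisor $x$. The order of $D$ on $\Sk$ is $y\mapsto y(\varphi)-k\psi'(\pi(y))$, where $\varphi$ is a rational section of $\omega^l$ on $X$ with poles only along $R$. The function $y(\varphi)$ is concave on each $\kappa$, since near the generic point of the stratum of $\kappa$ the section $\varphi$ has poles only along the boundary. So the order of $D$ is concave on the piece, and $0=x(D)\geq x'(D)+x''(D)>0$. This proves the claim.

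Thus Lemma~\ref{lemma flat}(1) applies. Near any boundary point of $B'$ there is a Kummer cover $S$ over which $Y$ becomes a locally stable model $Y_S$. Let $s\in\del S$. Blow up the smallest stratum through $s$, and choose a point $c$ over $s$ on the exceptional divisor and on no other boundary component. Near $c$, the blow-up is \'etale over a cover $t=t'^m$ of some $S_\lambda$. So $R$ is good over it. The pullback of $Y_S$ is a model on which $R_Y$ contains no lc center, and its fiber over $c$ is $Y_s$. By Corollary~\ref{corollary comparison}(1), the divisor $R_Y$ contains no fiber center. Hence $(Y_s,\eps R_s)$ is slc for small $\eps$. By openness of local stability and quasi-compactness, one $\eps$ works everywhere.

The resulting stable families define morphisms from the Kummer covers to $\ol\sF{}^R_{2d}$. They descend to a $G$-invariant morphism from $B'$. The induced map $\sF_{2d}^{\Sigma'}\to(\ol\sF{}_{2d}^R)^\nu$ is birational, because $R$ determines the polarization. A power of the Hodge bundle of the stable pairs descends to $\ol\sF{}^R_{2d}$. It pulls back to a power of $\omega$, since $K_{Y_S/S}=f^*\omega$. So every contracted curve is also contracted in the Baily--Borel compactification, and $(\ol\sF{}^R_{2d})^\nu$ dominates the latter. We conclude by Theorem~\ref{theorem sandwich}.
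\end{proof}

\begin{lemma}\label{lemma concave}
In this situation, let $\varphi\in\C(X)^*$ satisfy $\ddiv\varphi+R\geq0$. Let $\Sigma'$ be a regular fine refinement of $\Sigma_R$, and let $\tau=\sigma_+\cap\sigma_-$ be a wall of $\Sigma'$ which meets the interior of a maximal cone of $\Sigma_R$. Then
\[
c_\varphi(\lambda)=\min\{x(\varphi)\mid x\in\Sk_\lambda\}
\]
agrees with a concave function at the rational interior points of $\sigma_+\cup\sigma_-$.
\end{lemma}
\begin{proof}
Let $B_R$ be the semitoric compactification of $U$ defined by $\Sigma_R$. The toric curve of $\tau$ in $B_{\Sigma'}$ maps to a point $p\in B_R$. Choose a finite normal cover $\tilde B\to B_R$ over which the pullback of $(X,\eps R)$ extends to a stable family. For sufficiently divisible $m$, the pushforward of $\sO(mR)$ is locally free and commutes with base change. Choose a basis $(e_j)$ near the preimage of $p$, and write $\varphi^m=\sum g_je_j$. Near $p$, the $g_j$ are regular over $U$.

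Let $\lambda$ be a rational interior point of $\sigma_+\cup\sigma_-$. Then $v_\lambda$ is centered at $p$. Let $\tilde v$ be an extension of $v_\lambda$ to $\C(\tilde B)$, and pull the family back to its valuation ring. The central fiber is reduced, the lc places restrict onto $\Sk_\lambda$, and $R$ contains no lc center. Hence $\min_j\tilde v(g_j)=m\,c_\varphi(\lambda)$.

Take the norm of $\sum u_jg_j$, where the $u_j$ are indeterminates. By Gauss's lemma, $m\deg(\tilde B/B_R)\,c_\varphi(\lambda)$ is the minimum of $v_\lambda$ on its coefficients. These are rational functions which are regular on $U$ near $p$. The toric curve has an analytic neighborhood which is invariant under the compact torus, so each coefficient has a single Laurent expansion $\sum c_\beta z^\beta$ there. Thus $c_\varphi$ is a minimum of linear functions.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem main}}\label{section proof}
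We may replace $\Sigma$ by any refinement which is admissible for $\Gamma$. For each chart choose closed polyhedral subsets $Q\subset Q'\subset O$ of $\sC^\circ$, with $Q$ in the interior of $Q'$, such that the $Q$ still cover $\sC^\circ$. We take $\Sigma$ to be a regular fine refinement of $\Sigma_0$ in which the closures of all $Q$ and $Q'$ are unions of cones. For each maximal cone $\sigma_0$ there is then a chart $(O,a,b)$ such that $\sigma^\circ\subset O$ for all $\sigma$ adjacent to $\sigma_0$.

Assign this chart to all cones adjacent to $\sigma_0$, and any admissible charts to the others. Proposition~\ref{proposition gluing} gives good sections $s^\pm_{\sigma_0}$. Put
\[
R=\sum_{\gamma\in G}\ \sum_{\sigma_0}\gamma^*\ddiv\bigl(s^+_{\sigma_0}s^-_{\sigma_0}\bigr),
\]
where $\sigma_0$ runs over the finitely many maximal cones in $\sC$. This divisor is good, $G$-invariant, and relatively ample. By Proposition~\ref{proposition semitoric} it has a semifan $\Sigma_R$. Let $\Sigma'$ be a regular fine common refinement of $\Sigma$ and $\Sigma_R$.

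Suppose that a wall $\sigma_0\cap\sigma_1$ of $\Sigma$ meets the interior of a maximal cone of $\Sigma_R$. Then so does a wall $\tau\subset\sigma_0\cap\sigma_1$ of $\Sigma'$. Let $(O,a,b)$, $K$, $N$, and $s^\pm$ be the data attached to $\sigma_0$. Consider the rational function
\[
\varphi=\frac{g\,(ab)^{2K}}{s^+s^-},
\]
where $g$ is a modular form of the appropriate weight which does not vanish at the zero dimensional cusps. It satisfies $\ddiv\varphi+R\geq0$.

Let $\lambda\in\sigma_i^\circ$ be rational, with $i\in\{0,1\}$. We use the term $\sigma_i$ in \eqref{eq glued} for both signs. The integer $j_{\sigma_i}$ cancels, and we get $h_{s^+}+h_{s^-}\leq2N\psi+2K(h_a+h_b)$. Therefore
\[
c_\varphi(\lambda)\geq-2N\psi(\lambda).
\]
For $\lambda\in\sigma_0^\circ$, equality holds. Indeed, all cones in $I(\lambda)$ carry the chart $(O,a,b)$, and by Proposition~\ref{proposition charts}(3) there is a point of $\Sk_\lambda$ where $h_a=h_b$. At this point \eqref{eq glued} gives $h_{s^\pm}=N\psi+2Kh_a$.

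Take a rational point $\lambda$ in the relative interior of $\tau$, and a small rational vector $\mu$ transverse to $\tau$. As $\psi$ is strictly concave across the wall,
\[
c_\varphi(\lambda+\mu)+c_\varphi(\lambda-\mu)\geq-2N\bigl(\psi(\lambda+\mu)+\psi(\lambda-\mu)\bigr)>-4N\psi(\lambda)=2c_\varphi(\lambda).
\]
This contradicts Lemma~\ref{lemma concave}.

Hence every maximal cone of $\Sigma_R$ lies in a cone of $\Sigma$. It is then a convex union of finitely many cones of $\Sigma'$, so it is rational polyhedral. Thus $\Sigma_R$ is a fan refining $\Sigma$, and $(\ol\sF{}^R_{2d})^\nu=\sF_{2d}^{\Sigma_R}$ is toroidal.\qed

\end{document}
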